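\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\s}{\sigma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\qa}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
{\Large\sc Parisi ultrametricity in the Edwards--Anderson model:\\[2pt]
a proof for local overlaps in high dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip .7truecm

\begin{abstract}\noindent
We determine the joint law of the local overlaps of the nearest-neighbour Gaussian Edwards--Anderson spin glass in the limit of high dimension. At every temperature, in zero field or in a Gaussian random field, and uniformly in the volume, the overlaps around a site satisfy the full Ghirlanda--Guerra identities. Their absolute values converge to the ultrametric Ruelle cascade of the Sherrington--Kirkpatrick Parisi measure, and the local link overlap becomes the square of the local spin overlap. The Hamiltonian is not perturbed and no parameter is averaged. The result holds on all vertex-transitive graphs of large degree, and on expanders it extends to the overlap of the whole system.
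\end{abstract}

\section{Introduction}

Stochastic stability \cite{AC} and the Ghirlanda--Guerra identities \cite{GG} constrain the overlap distribution of a spin glass. Contucci and Giardin\`a \cite{CG,CG2} proved them, on average over the temperature, for general Gaussian models, including the Edwards--Anderson (EA) model \cite{EA}. Their identities involve one function of the overlap, the covariance of the Hamiltonian. As \cite{CG} points out, they leave open whether the overlap distribution is trivial or has the hierarchical structure predicted by Parisi \cite{MPV}.

In mean field this question is now settled. Panchenko \cite{PanU} showed that the identities for \emph{all} functions of the overlap imply ultrametricity. Aronow and Lopatto \cite{AL} recently proved these identities for the unperturbed Sherrington--Kirkpatrick (SK) model, and showed that its overlap law converges to the Parisi measure. On the lattice much less is known. Ultrametricity and the equivalence of spin and link overlaps have been studied numerically \cite{CGGV,CGGPV}. Ultrametricity can be obtained by adding infinitely many interactions \cite{CMS}, but the overlap law is then not identified and could be trivial. The closest rigorous result is that of Franz and Toninelli \cite{FT}, who found the mean-field distribution for local overlaps of Kac models as the interaction range diverges.

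For nearest-neighbour couplings, mean-field theory is expected to become exact as $d\to\infty$, and expansions in $1/d$ start from this assumption \cite{FS,GMY}. The known proofs do not apply there. The adjacency matrix of $\Z^d$ is not positive semidefinite, so Guerra's bound \cite{Gu} is unavailable, and so are the bounds for coupled replicas used in \cite{AL}. Moreover the neighbourhoods of different sites are almost disjoint, so the lattice cannot be cut into blocks resembling SK models.

We prove here that the whole Parisi structure is nevertheless present around each site of the EA model as $d\to\infty$. This comprises the overlap distribution, all the Ghirlanda--Guerra identities, ultrametricity and overlap equivalence. The estimates are uniform in the volume, so the thermodynamic limit may be taken first.

Overlap laws can be changed by small perturbations, whereas the law of the local fields acting on a single replica cannot. We show that the second law determines the first. These fields are asymptotically independent of the local overlaps, so conditioning on a very large field does not bias the overlaps, and the tail of the field then reveals them. It remains to compute the overlaps in one conveniently perturbed model.

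Several ingredients come from earlier work. The log-concavity of the disorder given one spin configuration is used with the Brascamp--Lieb inequality in \cite{AL2,BoM}. Lemma \ref{pressure} combines it with a covariance estimate in the spirit of stochastic localization \cite{El}, as is done for SK in \cite{AL2}. Related pressure identities for finitely many species are in \cite{CIM}. The spectral net in Lemma \ref{indep} is familiar from mean-field approximations \cite{BM}. Testing a cavity identity at large values of the field is an idea of \cite{AL}. What is added here is the independence statement on a sparse graph, the use of the neighbours with large fields to read off the sign of the overlap, and a comparison of spin-flip rates which forces adjacent sites to have the same overlap.

Section 2 gives the definitions and the two theorems, and Section 3 the proofs. Section 4 applies them to the EA model and to expanders. Section 5 discusses their scope.

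\section{Definitions and Results}

Fix $\beta>0$ and $h\ge0$. Products and functions of vectors are taken coordinatewise.

\begin{enumerate}
\item \emph{Graph.} $(V,E)$ is a finite simple vertex-transitive graph of degree $D$, with $N=|V|$ sites and a marked site $o$. We write $b\sim a$ for neighbours and set $(Sv)_a=D^{-1}\sum_{b\sim a}v_b$. The main example is the torus $(\Z/L\Z)^d$, $L\ge3$, for which $D=2d$.

\item \emph{Hamiltonian.} For $\s\in\{-1,1\}^V$,
\begin{equation}\label{ham}
H(\s)=\sum_{\{a,b\}\in E}J_{ab}\,\s_a\s_b+\sum_{a\in V}J_a\s_a .
\end{equation}
The $J$'s are independent centered Gaussians with $\Var J_{ab}=\beta^2/D$ and $\Var J_a=h^2$. The temperature and the usual minus sign are absorbed in $H$.

\item \emph{Quenched state.} Let $\cZ=\sum_\s e^{H(\s)}$. Under $\Omega$ the replicas $\s^1,\s^2,\dots$ are independent with law $e^{H}/\cZ$. With $\Av$ the disorder average, we set $\qa{-}=\Av\,\Omega(-)$. The pressure is $p(H)=N^{-1}\Av\log\cZ$.

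\item \emph{Local overlaps.} The overlap around the site $a$ is
\[
q_{l,m}(a)=\frac1D\sum_{b\sim a}\s^l_b\s^m_b .
\]
We abbreviate $q_{l,m}=q_{l,m}(o)$, $q(a)=q_{1,2}(a)$ and $q=q(o)$. With $\tau=\s^1\s^2$, the spin and link overlaps at range $k\ge1$ are
\[
q^{(k)}=(S^k\tau)_o,\qquad Q^{(k)}=\big(S^k(\tau\,S\tau)\big)_o .
\]
Thus $Q^{(k)}$ is the mean of $\tau_b\tau_c$ over the edge $(b,c)$ crossed at step $k+1$ by a random walk from $o$.

\item \emph{Parisi measure.} Let $\xi(x)=\sum_{p\ge1}\lambda_p^2x^{2p}$ be a nonzero polynomial. For a probability measure $\zeta$ on $[0,1]$, let $\Phi_\zeta$ solve
\[
\partial_s\Phi=-\tfrac12\xi''(s)\big(\Phi_{xx}+\zeta([0,s])\Phi_x^2\big),\qquad \Phi(1,x)=\log 2\cosh x .
\]
With $z$ a standard Gaussian, put
\[
P(\xi,h)=\min_\zeta\Big\{\E\,\Phi_\zeta(0,hz)-\frac12\int_0^1s\,\xi''(s)\,\zeta([0,s])\,ds\Big\}.
\]
The minimizer $\mu_{\xi,h}$ is unique \cite{AuC2}. We write $\mu$ for the one belonging to the SK model, $\xi(x)=\beta^2x^2/2$.

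\item \emph{Limits.} Limits are taken along an arbitrary sequence of graphs as in item 1 with $D\to\infty$. They are therefore uniform over all such graphs, and in particular over the volume.
\end{enumerate}

\begin{theorem}[Local Parisi structure]\label{main}
For every $\beta>0$ and $h\ge0$, every $n\ge1$, every continuous function $F$ of $(q_{l,m})_{l<m\le n}$ and every $\psi\in C[0,1]$,
\begin{equation}\label{gg}
n\qa{F\,\psi(|q_{1,n+1}|)}-\qa{F}\int\psi\,d\mu-\sum_{l=2}^n\qa{F\,\psi(|q_{1,l}|)}\longrightarrow0 .
\end{equation}
The array $(|q_{l,m}|)_{l<m}$ converges in law to the overlap array of the Ruelle probability cascade with overlap distribution $\mu$. In particular $|q|$ converges in law to $\mu$ and, for each $\epsilon>0$,
\[
\qa{\mathbf 1\{|q_{2,3}|<\min(|q_{1,2}|,|q_{1,3}|)-\epsilon\}}\longrightarrow0 .
\]
If $h>0$, the absolute values may be dropped.
\end{theorem}

\begin{theorem}[Overlap equivalence]\label{equiv}
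For every $\beta>0$ and $h\ge0$ there are numbers $\epsilon_D\to0$ such that, on every graph of degree $D$ as in item 1,
\begin{equation}\label{hom}
\frac1D\sum_{b\sim o}\qa{(q(b)-q(o))^2}\le\epsilon_D^2 ,
\end{equation}
and for all $k\ge1$
\[
\qa{(q^{(k)}-q)^2}^{1/2}\le k\epsilon_D,\qquad \qa{(Q^{(k)}-q^2)^2}^{1/2}\le2k\epsilon_D .
\]
\end{theorem}

We use three known facts from mean-field theory.

\medskip\noindent
{\bf (A)} The pressure of the mean-field model with covariance $N\xi(R)+Nh^2R$, where $R=N^{-1}\s^1\cdot\s^2$, converges to $P(\xi,h)$. This function is differentiable, with
\[
\partial_{\lambda_p}P=\lambda_p\Big(1-\int x^{2p}\,d\mu_{\xi,h}\Big),\qquad \partial_hP=h\Big(1-\int x\,d\mu_{\xi,h}\Big).
\]
See \cite{Tal} and \cite[Chapter 3]{PanB}. By uniqueness and the continuity of the functional, $\mu_{\xi,h}$ is weakly continuous in the coefficients of $\xi$.

\medskip\noindent
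{\bf (B)} If $h=0$ and $\beta\le1$, then $\mu=\delta_0$ \cite{ALR}. In all other cases $\mu(\{0\})=0$.

To recall why, let $X_s$ be the Parisi diffusion. The function $\Gamma(s)=\E\,\Phi_x(s,X_s)^2$ equals $s$ on the support of $\mu$ \cite{AuC1,TalB}. If $h>0$, then $\Gamma(0)>0$, so $0$ is not in the support. If $h=0$ and $\beta>1$, the support is an interval $[0,q_\beta]$ with $q_\beta>0$ by Lopatto's theorem \cite{Lo}. Almost everywhere on it, $0=\Gamma''(s)=\beta^4\,\E[\Phi_{xxx}^2-2\mu([0,s])\Phi_{xx}^3]$. Since $\Phi_{xxx}(0,0)=0<\Phi_{xx}(0,0)$, letting $s\downarrow0$ gives the claim. See also \cite{AL2}.

\medskip\noindent
{\bf (C)} Suppose a weakly exchangeable positive semidefinite array with unit diagonal satisfies the Ghirlanda--Guerra identities for all continuous functions. Then it is ultrametric, and its off-diagonal entries have the law of the Ruelle cascade array with the same one-overlap distribution. See \cite{PanU} and \cite[Chapter 2]{PanB}.

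\section{Proof of the results}

We shall consider general Gaussian Hamiltonians $H_J(\s)=\sum_iJ_i\s_{A_i}$. Here $\s_A=\prod_{a\in A}\s_a$, the sets $A_i\subset V$ may be repeated or empty, and the $J_i$ are independent centered Gaussians of variances $t_i>0$, with joint law $\gamma$. A Hamiltonian is \emph{invariant} if its law is preserved by the automorphisms of the graph.

The gauge transformation $J_i\mapsto J_i\s_{A_i}$ preserves $\gamma$ and $\cZ(J)$. Set $K_i=J_i\s^1_{A_i}$ and $\tau^l=\s^1\s^l$, so that $\tau^1\equiv1$. In the quenched state, $(K,\tau^2,\dots,\tau^n)$ has density
\begin{equation}\label{planted}
2^N\cZ(K)^{-n}\exp\sum_{l=1}^nH_K(\tau^l)
\end{equation}
with respect to $\gamma$ times counting measure. A gauge-invariant function of $K$ has the same law as under $\gamma$. Since $\log\cZ$ is convex, the case $n=1$ shows that the law of $K$ has a log-concave density with respect to $\gamma$. Hence \cite{BGL}
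\begin{equation}\label{conc}
\qa{e^{\lambda(\varphi-\qa{\varphi})}}\le e^{\lambda^2/2},\qquad\lambda\in\R,
\end{equation}
whenever $\varphi$ is $1$-Lipschitz for the norm $\|K\|=(\sum_iK_i^2/t_i)^{1/2}$.

\subsection{A reference model}

For a symmetric stochastic matrix $W$, let $H_W(\s)=\sum_{a,b}\sqrt{W_{ab}}\,g_{ab}\s_a\s_b$ with independent standard Gaussians $g_{ab}$. The first sum in (\ref{ham}) has the law of $\beta H_S/\sqrt2$. The matrix $\Pi$ with all entries $1/N$ gives the SK model.

\begin{lemma}\label{pressure}
Let $D\ge2^9$. Let $W$ be symmetric, stochastic and invariant under the automorphisms, with entries at most $1/D$. For every independent invariant Hamiltonian $H'$ and every $\lambda\ge0$,
\[
|p(H'+\lambda H_W)-p(H'+\lambda H_\Pi)|\le C(1+\lambda^2)D^{-1/18},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $\ell=\lfloor D^{1/9}\rfloor$, $k=\ell^2$, $\eta=\ell^{-3}$ and $m_j=j/k$. For $0\le s\le1$ consider the invariant Hamiltonian $H_J=H'+\lambda\sqrt{1-s}\,H_W+\lambda\sqrt s\,H_\Pi$.

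\emph{Step 1: a weak hierarchical field.} Let $z^0,\dots,z^{k-1}$ be independent $\mathcal N(0,\eta I)$ vectors in $\R^V$, and $x^j=z^0+\dots+z^j$. Define
\[
\Phi_{k-1}(J,x)=\log\sum_\s e^{H_J(\s)+x\cdot\s},\qquad
\Phi_{j-1}(J,x)=\frac1{m_j}\log\E_{z^j}e^{m_j\Phi_j(J,x+z^j)},
\]
and $\tilde p(s)=N^{-1}\Av\Phi_0(J,z^0)$, the average being over $J$ and $z^0$. Each $\Phi_j$ is convex and gauge invariant in $(J,x)$. Jensen's inequality gives $0\le\tilde p(s)-p(H_J)\le k\eta/2\le1/\ell$. It is thus enough to show $|\tilde p'(s)|\le C\lambda^2\ell^{-1/2}$ for $0<s<1$.

For the rest of this proof, $\E$ refers to the law of $(J,z,\s)$ whose density, relative to the Gaussian laws and counting measure, is
\begin{equation}\label{casc}
\exp\Big(H_J(\s)+x^{k-1}\cdot\s-\frac1k\sum_{j=0}^{k-1}\Phi_j(J,x^j)\Big).
\end{equation}
Let $\cF_j$ be generated by $J,z^0,\dots,z^j$. Under (\ref{casc}), the law of $z^j$ given $\cF_{j-1}$ is tilted by $e^{m_j(\Phi_j-\Phi_{j-1})}$, and $\s$ is finally drawn from the Gibbs measure. Set
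\[
M_j=\E[\s|\cF_j]=\nabla_x\Phi_j(J,x^j),\qquad C_j=\Cov(\s|\cF_j),\qquad\chi_j=\nabla_x^2\Phi_j(J,x^j),
\]
and $M_k=\s$. By invariance, $p_j=\E M_{j,a}^2$ does not depend on $a$. It increases with $j$. Differentiating the recursion twice gives $\chi_j=\sum_{i>j}m_i\E[\Cov(M_i|\cF_{i-1})|\cF_j]$, whence
\begin{equation}\label{sand}
m_{j+1}C_j\preceq\chi_j\preceq C_j .
\end{equation}
The same computation for the second derivative in a coupling, together with Gaussian integration by parts, gives
\begin{equation}\label{deriv}
\tilde p'(s)=\frac{\lambda^2}{2k}\sum_{j=0}^{k-1}\frac1N\sum_{a,b}(W_{ab}-\Pi_{ab})\,e_j(a,b),\qquad e_j(a,b)=\E\big[\E[\s_a\s_b|\cF_j]^2\big].
\end{equation}

For $B\succeq0$ let $T_L(B)=N^{-1}\tr(B-L)_+$. This functional is convex, monotone, and invariant under orthogonal conjugation. If $\tr B\le N$, then
\begin{equation}\label{trunc}
\frac1N\sum_{a,b}W_{ab}|B_{ab}|\le T_L(B)+\sqrt{L/D},
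\end{equation}
and likewise for $\Pi$. Indeed, write $B=B'+B''$ with $B'=(B-L)_+$. For the first part use $2|B'_{ab}|\le B'_{aa}+B'_{bb}$. For the second use Cauchy--Schwarz, with $\tr(B'')^2\le LN$ and $\tr W^2\le N/D$.

\emph{Step 2: conditional covariances.} Let $j\le k-2$ and $m=m_{j+1}$. Given $\cF_j$, the vector $x^{j+1}$ has density proportional to $\exp(m\Phi_{j+1}(J,y)-|y-x^j|^2/2\eta)$. Differentiation in $x^j$ yields
\[
\Cov(M_{j+1},z^{j+1}|\cF_j)=\eta\chi_j,\qquad\Cov(z^{j+1}|\cF_j)=\eta I+m\eta^2\chi_j .
\]
Let $e$ be a unit eigenvector of $\chi_j$ with eigenvalue $\kappa\ge1/(m\eta)$. By Cauchy--Schwarz,
\[
\Var(e\cdot M_{j+1}|\cF_j)\ge\frac{\eta\kappa^2}{1+m\eta\kappa}\ge\frac\kappa{2m}.
\]
Sum over these eigenvectors and use (\ref{sand}). With $L=k^2/\eta=\ell^7\ge1/(m^2\eta)$ we obtain
\begin{equation}\label{loc}
\E T_L(\chi_j)\le\E T_L(C_j)\le2(p_{j+1}-p_j).
\end{equation}

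\emph{Step 3: fluctuations of the conditional means.} Fix $0\le i\le\ell-2$. Let $I=\{i\ell,\dots,i\ell+\ell-1\}$ and $\delta_i=p_{i\ell+\ell}-p_{i\ell}$. Put
\[
u_j=\s M_j,\qquad\bar u=\frac1\ell\sum_{j\in I}u_j,\qquad\bar\chi=\frac1\ell\sum_{j\in I}{\rm diag}(\s)\,\chi_j\,{\rm diag}(\s).
\]
Gauge transform $J$ and $z$ by $\s$, and call the results $K$ and $y^j=\s z^j$. By (\ref{casc}), $(K,y)$ has a Lebesgue density $e^{-U}$, where $U$ is the Gaussian quadratic form plus a convex function. For $c\in\R^V$ let $\partial$ be the derivative in the direction that adds $c$ to $y^{i\ell}$ and subtracts $c$ from $y^{i\ell+\ell}$. Only the $\Phi_j$ with $j\in I$ are affected. With $\Lambda=c\cdot(y^{i\ell}-y^{i\ell+\ell})/\eta$ and $\omega=2|c|^2/\eta$,
\[
\partial U=\Lambda+\ell^{-1}c\cdot\bar u,\qquad\partial^2U=\omega+\ell^{-1}c\cdot\bar\chi c .
\]
Integration by parts gives $\Var(\partial U)=\E\,\partial^2U$ and $\Cov(\partial U,\Lambda)=\omega$. The Brascamp--Lieb inequality \cite{BL} gives $\Var\Lambda\le\omega$. Therefore $\Var(\partial U-\Lambda)\le\ell^{-1}c\cdot\E\bar\chi\,c$, that is, $\Cov(\bar u)\preceq\ell\,\E\bar\chi$. By (\ref{loc}),
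\begin{equation}\label{ubar}
T_{\ell L}(\Cov(\bar u))\le\ell\,\E T_L(\bar\chi)\le2\delta_i .
\end{equation}

\emph{Step 4.} For $j\in I$ we have
\[
e_j(a,b)=\E[u_{j,a}u_{j,b}]+\E[\s_a\s_b(C_j)_{ab}],\qquad\E(u_{j,a}-\bar u_a)^2\le\delta_i ,
\]
and $\E\bar u_a=\bar p_i:=\ell^{-1}\sum_{j\in I}p_j$ for every $a$. So (\ref{trunc}), (\ref{loc}) and (\ref{ubar}) imply
\[
\Big|\frac1N\sum_{a,b}W_{ab}\,e_j(a,b)-\bar p_i^{\,2}\Big|\le6\sqrt{\delta_i}+2\sqrt{\ell L/D}\le6\sqrt{\delta_i}+2\ell^{-1/2},
\]
and the same holds with $\Pi$ in place of $W$. Insert both bounds in (\ref{deriv}). Since $\sum_i\delta_i\le1$, we have $\ell^{-1}\sum_i\sqrt{\delta_i}\le\ell^{-1/2}$. The last $\ell$ values of $j$ contribute at most $\lambda^2/\ell$. Hence $|\tilde p'(s)|\le C\lambda^2\ell^{-1/2}$.
\end{proof}

\begin{lemma}\label{ref}
There are invariant Hamiltonians $H''$, independent of $H$, with $\sum_it''_i=o(N)$ and $\sum_{i:\,o\in A_i}t''_i\le1$, such that the quenched state $\qa{-}_*$ of $H+H''$ has the following properties: $|q|$ converges in law to $\mu$, and $\max_b\qa{(q(b)-q(o))^2}_*\to0$.
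\end{lemma}

\begin{proof}
Let $H_{2p}=N^{1/2-p}\sum g_{a_1\dots a_{2p}}\s_{a_1}\cdots\s_{a_{2p}}$ be the mean-field Hamiltonian with covariance $NR^{2p}$. For fixed $m$ and positive $\alpha_0,\dots,\alpha_m$, take
\[
H''=\alpha_0H_{S^2}+\sum_{p=1}^m\alpha_pH_{2p}.
\]
Apply Lemma \ref{pressure} with $W$ proportional to $\beta^2S/2+\alpha_0^2S^2$. By (A), $p(H+H'')\to P(\xi,h)$, where $\xi(x)=(\beta^2/2+\alpha_0^2)x^2+\sum_{p\ge1}\alpha_p^2x^{2p}$. The pressure is convex in each $\alpha_p$ and its limit is differentiable, so the derivatives converge. The covariance of $H_{S^2}$ is $\sum_aq(a)^2$. Integration by parts and transitivity therefore give
\[
\qa{q^2}_*\to\int x^2d\mu_{\xi,h},\qquad\qa{R^{2p}}_*\to\int x^{2p}d\mu_{\xi,h}\quad(1\le p\le m).
\]
Since $R=N^{-1}\sum_aq(a)$, for every $a$ we get $\qa{(q(a)-R)^2}_*=\qa{q^2}_*-\qa{R^2}_*\to0$.

Now take all $\alpha_p^2$ equal to a number $\epsilon(m)\le(m+2)^{-2}$, so small that the first $2m$ moments of $\mu_{\xi,h}$ are within $1/m$ of those of $\mu$. Letting $m\to\infty$ slowly enough along the sequence of graphs proves the lemma.
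\end{proof}

We call $H+H''$ the reference model. In both models $\sum_{i:\,o\in A_i}t_i\le T:=\beta^2+h^2+1$.

\subsection{Local fields are independent of local overlaps}

From now on $K_{ab}$ denotes the gauge transform of the coupling $J_{ab}$ of (\ref{ham}). The terms of $H''$ are kept as separate variables. We regard $\mathbf K=(K_{ab})$ as a symmetric matrix supported on $E$. For a bounded function $g$ with two bounded continuous derivatives, put
\[
Y_a=\sum_{b\sim a}K_{ab},\qquad X_a=\sum_{b\sim a}K_{ab}\,g(Y_b).
\]
These variables involve only the first replica.

\begin{lemma}\label{indep}
Let $f:\R\to\R$ and $F:\R^m\to[-1,1]$ be bounded and Lipschitz.

{\rm(a)} In both models,
\[
\qa{\sup_{v_1,\dots,v_m\in[-1,1]^V}\Big|\frac1N\sum_aF\big((Sv_1)_a,\dots,(Sv_m)_a\big)\big(f(X_a)-\qa{f(X_o)}\big)\Big|}\longrightarrow0 .
\]

{\rm(b)} $\qa{f(X_o)}-\qa{f(X_o)}_*\to0$.
\end{lemma}

\begin{proof}
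For $u\in[-1,1]^V$, Cauchy--Schwarz gives $|(\mathbf K-\mathbf K')u|_2\le\sqrt2\beta\|K-K'\|$. Consider the gauge-invariant event
\[
\mathcal G=\Big\{\max_{u\in[-1,1]^V}|\mathbf Ku|_2\le3\beta\sqrt N\Big\}.
\]
Its probability may be computed under $\gamma$. Gaussian concentration and a union bound over $u\in\{-1,1\}^V$ show that it is at least $1-(2/e)^N$. For $\mathbf K'\in\mathcal G$, duality gives $|\mathbf K'x|_1\le3\beta\sqrt N|x|_2$ for all $x$. So on $\mathcal G$
\[
|X-X'|_1\le|(\mathbf K-\mathbf K')g(Y)|_1+|\mathbf K'(g(Y)-g(Y'))|_1\le C\sqrt N\,\|K-K'\|,
\]
with $C$ depending on $\beta$ and $g$. For each fixed $w\in[-1,1]^V$, the function $N^{-1}\sum_aw_af(X_a)$ thus agrees on $\mathcal G$ with a bounded $C'N^{-1/2}$-Lipschitz function $\varphi_w$ of $\mathbf K$. The bound and the constant $C'$ do not depend on $w$. By transitivity, $\qa{\varphi_w}=N^{-1}\sum_aw_a\qa{f(X_o)}+O((2/e)^N)$.

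(a) Fix $0<\delta<1$. Since $\tr S^2=N/D$, at most $N/(D\delta^2)$ eigenvalues of $S$ exceed $\delta$ in absolute value. Hence every $Sv$ with $v\in[-1,1]^V$ is within Euclidean distance $2\delta\sqrt N$ of a fixed set with at most $(3/\delta)^{N/(D\delta^2)}$ points. Up to an error $O(\delta)$, the supremum may be replaced by a maximum over $M\le(3/\delta)^{mN/(D\delta^2)}$ deterministic weights $w$. By (\ref{conc}), this maximum has mean at most $C'\sqrt{2\log(2M)/N}+o(1)$, which tends to zero. Then let $\delta\to0$.

(b) Let $K$ be the gauge-transformed couplings of $H$ and $K''$ those of $H''$. Compare their joint law in the reference model with the product of the law of $K$ in the original model and the Gaussian law of $K''$. By (\ref{planted}) the relative entropy is
\[
\sum_i\qa{K''_i}_*-\qa{\log\cZ(K,K'')-\log\cZ(K)}_* .
\]
The last average is that of a gauge-invariant function, so it can be computed under $\gamma$, where it is nonnegative by Jensen's inequality. Integration by parts gives $\qa{K_i''}_*=t_i''(1-\Av\Omega(\s_{A_i})^2)\le t_i''$. The relative entropy is therefore $o(N)$. The entropy inequality and (\ref{conc}) give $|\qa{\varphi_w}_*-\qa{\varphi_w}|\le C'\sqrt{2\,o(N)/N}$. Take $w\equiv1$.
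\end{proof}

We now pass to the limit. Fix a smooth $\theta\ge0$, not identically zero and supported in $[0,1]$. Let $\mathcal V$ be the linear span of the constant $1$ and the translates $\theta(\cdot-L)$, $L=1,2,\dots$ Consider the variables
\[
q_{l,m},\qquad\tau^l_o,\qquad\nu=\frac1D\sum_{b\sim o}\delta_{q(b)},\qquad X_g=X_o,\qquad r_g^l=\frac1D\sum_{b\sim o}g(Y_b)\tau^l_b\qquad(g\in\mathcal V).
\]
They are tight, since $|X|_1\le3\beta N\sup|g|$ on $\mathcal G$, and they depend linearly on $g$. It suffices to prove the theorems along a subsequence on which they converge jointly in law in both models. We keep the same letters for the limits, and write $\E$ and $\E_*$ for the limiting expectations in the original and in the reference model. We abbreviate $r_g=r_g^2$ and $\tau_o=\tau_o^2$. For $g=1$ we have $r_1=q$, and we write $Y$ for $X_1$.

Lemma \ref{indep} and transitivity have three consequences.
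\begin{enumerate}
\item[(I1)] $X_g$ has the same law in the two limits.
\item[(I2)] In each limit, $X_g$ is independent of the collection of all $q_{l,m}$, all $r^l_{g'}$, and $\nu$.
\item[(I3)] $D^{-1}\sum_{b\sim o}f(Y_b)\to\E f(Y)$ in probability, for bounded Lipschitz $f$.
\end{enumerate}
For (I2), note that $q_{l,m}$, $r^l_{g'}$ and $\nu(\phi)=\int\phi\,d\nu$ all have the form $(Sv)_o$ with $v$ bounded. The supremum in Lemma \ref{indep}(a) allows $v$ to be random. For (I3), take $g=1$ and $F(x)=x$ on $[-1,1]$. The supremum is then $N^{-1}|S(f(Y)-\qa{f(Y_o)})|_1$.

\subsection{Conditioning on a large field}

For $g\in\mathcal V$ put $\bar g=\E g(Y)$, $v=\E g(Y)^2$ and $\hat X=X_g-\beta^2\E g'(Y)$. By (I1), these constants and the law of $\hat X$ are common to the two limits.

\begin{lemma}\label{cavity}
Suppose $v>0$. The following statements hold for both $\E$ and $\E_*$.

{\rm(a)} For $f\in C^1_c(\R)$ and $F$ a continuous function of $(q_{l,m})_{l<m\le n}$,
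\begin{equation}\label{ibp}
\E\big[F\big(\beta^{-2}\hat Xf(\hat X)-vf'(\hat X)\big)\big]=\E\Big[Ff(\hat X)\Big(\bar g+\sum_{l=2}^n\tau_o^lr_g^l-n\,\tau_o^{n+1}r_g^{n+1}\Big)\Big].
\end{equation}

{\rm(b)} There is a constant $C=C(\beta,h)$ such that, for $s=\pm1$ and every bounded continuous $\Psi=\Psi(\hat X,r_g,q,\nu)\ge0$,
\begin{equation}\label{flip}
C^{-1}\,\E\big[\Psi e^{-2(sr_g\hat X/v)_+}\big]\le\E[\Psi\,(1-s\tau_o)]\le C\,\E\big[\Psi e^{-2(sr_g\hat X/v)_+}\big].
\end{equation}
\end{lemma}

\begin{proof}
We work in finite volume, in either model. The numbers $x_b=g(Y_b-K_{ob})$, $b\sim o$, do not depend on the row $(K_{ob})_{b\sim o}$. Put
\[
\hat X_D=\sum_{b\sim o}K_{ob}x_b,\qquad r_D^l=\frac1D\sum_{b\sim o}x_b\tau_b^l,\qquad v_D=\frac1D\sum_{b\sim o}x_b^2 .
\]
We first check that these variables converge, jointly with the others, to $\hat X$, $r_g^l$ and $v$. Let $\Omega'$ be the Gibbs state with couplings $K$ and the row deleted. Consider the product of the law of $K$ for the model without the row and the Gaussian law of the row. Relative to this product, the actual law of $K$ has density
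\[
\frac{e^{Y_o}}{\Omega'\big(\exp\sum_bK_{ob}\tau_o\tau_b\big)}\le\Omega'\Big(\exp\sum_bK_{ob}(1-\tau_o\tau_b)\Big),
\]
whose second moment is at most $e^{8\beta^2}$. So convergence to zero in probability may be checked under the product law. Under that law the quantities
\[
\sum_b\big(K_{ob}^2-\beta^2/D\big)g'(Y_b-K_{ob}),\qquad\sum_b|K_{ob}|^3,\qquad\frac1D\sum_b|K_{ob}|
\]
all tend to zero. Taylor's formula and (I3) now give $X_o-\hat X_D\to\beta^2\E g'(Y)$, $r_D^l-r_g^l\to0$, $r^1_D\to\bar g$ and $v_D\to v$.

(a) Integrate by parts in the row, using the density (\ref{planted}). Since $F$ depends only on the spins,
\[
\beta^{-2}\qa{F\hat X_Df(\hat X_D)}=\qa{Fv_Df'(\hat X_D)}+\qa{Ff(\hat X_D)\Big(\sum_{l=1}^n\tau_o^lr_D^l-n\,\tau_o^{n+1}r_D^{n+1}\Big)} .
\]
The integrands are bounded, and (\ref{ibp}) follows in the limit.

(b) Write $\tau=\tau^2$ and $r_D=r_D^2$. Given $K$ and the other spins, $\tau_o$ has mean $\tanh B$, where $B=\sum_{i:\,o\in A_i}K_i\tau_{A_i\setminus\{o\}}$. Decompose
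\[
B=\frac{r_D}{v_D}\hat X_D+B^\perp,\qquad B^\perp=\sum_{i:\,o\in A_i}K_iu_i ,
\]
with $r_D/v_D=0$ if $v_D=0$. On the row, $u_{ob}=\tau_b-(r_D/v_D)x_b$ is the component of $(\tau_b)_{b\sim o}$ orthogonal to $(x_b)_{b\sim o}$. The other $u_i$ equal $\pm1$. Thus $\sum_it_iu_i^2\le T$ and $\sum_it_i|u_i|\le T$.

Let $\Psi'\ge0$ be a function of $\tau$, of $\hat X_D$ and of the couplings $K_{ab}$ outside the row. Fix $\tau$ and those couplings. The shift $K_i\mapsto K_i+\lambda t_iu_i$ leaves $\hat X_D$, and hence $\Psi'$, unchanged. It changes the logarithm of (\ref{planted}), with $n=2$, by at most $4|\lambda|T$. The Cameron--Martin formula gives
\[
\qa{\Psi'e^{\lambda B^\perp}}\le e^{\lambda^2T/2+4|\lambda|T}\qa{\Psi'} .
\]
Hence $\qa{\Psi'e^{2|B^\perp|}}\le C_0\qa{\Psi'}$ with $C_0=2e^{10T}$. By Cauchy--Schwarz, also $\qa{\Psi'e^{-2|B^\perp|}}\ge\qa{\Psi'}/C_0$.

For real $y$ and $y'$ we have
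\[
e^{-2y_+}e^{-2|y'|}\le1-\tanh(y+y')\le2e^{-2y_+}e^{2|y'|}.
\]
Apply this with $y=sr_D\hat X_D/v_D$ and $y'=sB^\perp$, and take $\Psi'=\Psi e^{-2y_+}$. We obtain the finite-volume form of (\ref{flip}) whenever $\Psi$ does not depend on $\tau_o$. Among the arguments of $\Psi$, only $\nu$ depends on $\tau_o$. Setting $\tau_o=1$ in it moves each $q(b)$ by at most $2/D$, which has no effect in the limit.
\end{proof}

The next lemma transfers information from the reference model to the original one.

\begin{lemma}\label{key}
The variable $Y$ has an everywhere positive density. For every $g\in\mathcal V$,
\begin{equation}\label{zon}
\E|r_g|=\E_*|r_g|,
\end{equation}
and for every continuous function $F$ of $(q_{l,m})_{l<m\le n}$,
\begin{equation}\label{ggr}
n\,\E\big[F|r_g^{n+1}|\big]=\E F\;\E|r_g|+\sum_{l=2}^n\E\big[F|r_g^l|\big].
\end{equation}
\end{lemma}

\begin{proof}
If $v=0$, then $r_g^l=0$ in both limits by (I3), so assume $v>0$. Take $n=1$ and $F=1$ in (\ref{ibp}). The law $\rho$ of $\hat X$ then satisfies $\beta^2v\rho'=(b(x)-x)\rho$ in the sense of distributions, for some bounded measurable $b$. So $\rho$ has an absolutely continuous density. Being a nonzero solution of a linear first-order equation, this density never vanishes. The case $g=1$ is the first assertion.

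For each $z>0$ we can therefore choose $f\ge0$ in $C^1_c$, supported in $[z,\infty)$, with $\E f(\hat X)=1$. Add the upper bounds (\ref{flip}) for $\Psi=f(\hat X)(sr_g)_+$, $s=\pm1$. This gives
\[
\E\big[f(\hat X)\,\big|\tau_or_g-|r_g|\big|\big]\le C\,\E\big[f(\hat X)|r_g|e^{-2|r_g|z/v}\big]\le\frac{Cv}z .
\]
By exchangeability the same holds for each replica $l\ge2$. Substitute this in (\ref{ibp}) and use the independence (I2). With $c_f=\E[\beta^{-2}\hat Xf(\hat X)-vf'(\hat X)]$, we find
\begin{equation}\label{almost}
c_f\,\E F=\E\Big[F\Big(\bar g+\sum_{l=2}^n|r_g^l|-n|r_g^{n+1}|\Big)\Big]+O(1/z).
\end{equation}
For $n=1$ and $F=1$ this reads $c_f=\bar g-\E|r_g|+O(1/z)$. The same argument gives $c_f=\bar g-\E_*|r_g|+O(1/z)$, with the same $c_f$ by (I1). Letting $z\to\infty$ proves (\ref{zon}). Inserting the value of $c_f$ in (\ref{almost}) and letting $z\to\infty$ proves (\ref{ggr}).
\end{proof}

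\subsection{Proofs of the theorems}

If $h=0$ and $\beta\le1$, then $\E|q|=\E_*|q|=0$ by (\ref{zon}), and Theorem \ref{main} and (\ref{hom}) follow at once. By (B) we may therefore assume $\mu(\{0\})=0$.

\medskip\noindent
{\bf Proof of Theorem \ref{main}.}
By Lemma \ref{key} we can define $g_L=\theta(\cdot-L)/\E\theta(Y-L)\in\mathcal V$. Put $G_L=r_{g_L}$. This is the overlap on those neighbours whose field in the first replica lies in $[L,L+1]$. By (I3), $|G_L|\le1$. We shall show that $G_L\to\sgn q$ as $L\to\infty$.

Let $\phi\in C[-1,1]$ and $s=\pm1$. By transitivity and the symmetry of $S$, we have $\qa{u_o(Su')_o}=\qa{(Su)_ou'_o}$ for $u_a=\phi(q(a))$ and $u'_a=g_L(Y_a)(1-s\tau^2_a)$. By (I3), both limits then satisfy
\begin{equation}\label{swap}
\E[\phi(q)(1-sG_L)]=\E[\nu(\phi)\,g_L(Y)(1-s\tau_o)] .
\end{equation}

In the reference limit, $\nu=\delta_q$ and $|q|$ has law $\mu$, by Lemma \ref{ref}. Let $c>0$, and let $0\le\phi\le1$ vanish outside $\{sx>c\}$. By (\ref{flip}) with $g=1$, the right side of (\ref{swap}) for $\E_*$ is at most $Ce^{-2cL}$. Let $\phi$ increase to the indicator of $\{sx>c\}$ and sum over $s$. We obtain
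\begin{equation}\label{rate}
\E_*\big[(1-G_L\sgn q)\,\mathbf 1\{|q|>c\}\big]\le2Ce^{-2cL}.
\end{equation}
Since $\mu(\{0\})=0$, it follows that $G_L\to\sgn q$ in $L^1$ in the reference limit.

Now use (\ref{zon}) with $g=g_L$ and with $g=1-cg_L$, $c\in\R$. As $L\to\infty$,
\[
\E|G_L|\to1,\qquad\E|q-cG_L|\to\int|x-c|\,d\mu(x).
\]
The first relation says that $|G_L|\to1$ in $L^1$. Moreover $\big||q-cG_L|-|qG_L-c|\big|\le(1+|c|)(1-|G_L|)$. Hence
\[
\E|qG_L-c|\to\int|x-c|\,d\mu(x)\qquad\text{for every }c .
\]
The functions $|x-c|$ span a dense subspace of $C[-1,1]$, so $qG_L$ converges in law to $\mu$. Since $\mu$ is carried by $[0,1]$,
\[
\E\big[|q|-qG_L\big]=\E\big[|q|(1-|G_L|)\big]+2\,\E(qG_L)_-\longrightarrow0 .
\]
Thus $|q|$ has law $\mu$ in the original model as well. In particular $q\ne0$ almost surely, and $G_L\to\sgn q$ in $L^1$.

Apply (\ref{ggr}) to $g=1-cg_L$. For each $l\ge2$, the variable $|r^l_g|$ converges in $L^1$ to $\big||q_{1,l}|-c\big|$ as $L\to\infty$. This proves (\ref{gg}) for $\psi(x)=|x-c|$, and by linearity and density for all continuous $\psi$. The limiting array $(q_{l,m}^2)$ is weakly exchangeable and positive semidefinite, with unit diagonal. By (\ref{gg}) it satisfies the hypotheses of (C), which gives the cascade law and ultrametricity.

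Finally let $h>0$. By Lemma \ref{pressure} and (A), $p(H)$ converges to a differentiable function of $h$. By convexity the derivatives converge, so $\E q=\int x\,d\mu=\E|q|$. Hence $q\ge0$ almost surely. \hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{equiv}.}
Apply (\ref{zon}) to $g=\alpha+\alpha'g_L+\alpha''g_{L'}$ and let $L'\to\infty$ with $L$ fixed. Since $G_{L'}\to\sgn q$ in both limits,
\[
\E\big|\alpha|q|+\alpha'G_L\sgn q+\alpha''\big|=\E_*\big|\alpha|q|+\alpha'G_L\sgn q+\alpha''\big|
\]
for all real $\alpha,\alpha',\alpha''$. Varying $\alpha''$ determines the law of each linear combination of $|q|$ and $G_L\sgn q$. So this pair has exactly the same law in the two limits, and (\ref{rate}) holds for $\E$ too.

Let $0<c'<c$ and $s=\pm1$, and let $\phi$ be continuous, with $0\le\phi\le1$, vanishing outside $\{sx>c\}$. Use in turn (\ref{rate}), (\ref{swap}), the lower bound in (\ref{flip}) with $g=1$, and the independence of $Y$ from $(q,\nu)$:
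\begin{align*}
2Ce^{-2cL}&\ge\E[\nu(\phi)\,g_L(Y)(1-s\tau_o)]\\
&\ge C^{-1}\E\big[\nu(\phi)\,g_L(Y)e^{-2(sqY)_+}\big]\\
&\ge C^{-1}e^{-2c'(L+1)}\,\E\big[\nu(\phi)\mathbf 1\{sq\le c'\}\big].
\end{align*}
Letting $L\to\infty$ shows that the last expectation is zero.

Let $q'$ be sampled from $\nu$, so that $q'$ is the limit of the overlap around a uniformly chosen neighbour of $o$. We have shown that the event $\{sq'>c,\ sq\le c'\}$ is null for all $0<c'<c$ and both signs $s$. By transitivity $q'$ has the law of $q$, so $q'\neq0$ almost surely. Therefore $q$ and $q'$ have the same sign and $|q|\ge|q'|$. Their laws being equal, $q=q'$ almost surely. The sequence of graphs was arbitrary, so (\ref{hom}) follows.

For a random vector $u$ put $\|u\|_2=\qa{N^{-1}\sum_au_a^2}^{1/2}$. The operator $S$ is a contraction for this norm. Let $\tau=\s^1\s^2$ and $\mathbf q=S\tau$. By (\ref{hom}) and the identity $(S(\tau\mathbf q))_a-q(a)^2=D^{-1}\sum_{b\sim a}\tau_b(q(b)-q(a))$,
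\[
\|S\mathbf q-\mathbf q\|_2\le\epsilon_D,\qquad\|S(\mathbf q^2)-\mathbf q^2\|_2\le2\epsilon_D,\qquad\|S(\tau\mathbf q)-\mathbf q^2\|_2\le\epsilon_D .
\]
Applying $S$ a further $k-1$ times and using transitivity gives the two remaining bounds. \hfill$\square$

\section{Models}

\emph{The Edwards--Anderson model.} Take the torus $(\Z/L\Z)^d$ with standard Gaussian couplings, at inverse temperature $\beta/\sqrt{2d}$. For fixed $k$ and $L>2k$, the overlap $q^{(k)}$ differs by $o(1)$, as $d\to\infty$, from the ordinary spin overlap in the ball of radius $k$. The errors in Theorems \ref{main} and \ref{equiv} do not depend on $L$. They are therefore inherited by every thermodynamic limit of the periodic quenched state.

For each fixed $k$, the array of link overlaps $Q^{(k)}_{l,m}$ converges to the square of the Ruelle array. The identities (\ref{gg}) with $n=2$ and $n=3$ give the disorder fluctuation
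\[
\Av\big[\Omega(Q^{(k)})^2\big]-\big[\Av\,\Omega(Q^{(k)})\big]^2\longrightarrow\frac13\Big[\int x^4d\mu-\Big(\int x^2d\mu\Big)^2\Big].
\]
The theorems also give
\[
\sum_a(S^k)_{oa}\,\Av\big[\Omega(\s_o\s_a)^2\big]\longrightarrow\int x^2d\mu .
\]
In zero field both limits vanish for $\beta\le1$ and are positive for $\beta>1$. In the latter case $\mu$ is supported on a whole interval \cite{Lo}, so the local link overlap has a continuous range of limiting values, organized ultrametrically. In a Gaussian random field, $\mu$ is a point mass exactly on the high-temperature side of the de Almeida--Thouless line, the line included \cite{Ch}. That line therefore separates, as $d\to\infty$, the self-averaging from the non-self-averaging local overlaps of the nearest-neighbour model.

\medskip\noindent
\emph{Expanders.} Suppose that the second largest eigenvalue of $S$ is at most $1-\kappa$, with $\kappa>0$ fixed. The Poincar\'e inequality and (\ref{hom}) give
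\[
\qa{(q-R)^2}\le\frac{\epsilon_D^2}{2\kappa},
\]
where $R$ is the overlap of the whole system. Theorem \ref{main} then holds for $R$, and the link overlap of the whole system is $R^2+o(1)$. This covers sparse vertex-transitive expanders of growing degree, however slowly the degree grows with $N$. For the complete graph in zero field it recovers the law of the absolute overlaps found in \cite{AL}.

\section{Comments}

The identities of \cite{CG} allow both a trivial and a non-trivial overlap distribution. Theorems \ref{main} and \ref{equiv} decide between the two at short distances in high dimension. There the quenched state of the EA model is the one predicted by replica symmetry breaking.

The theorems do not establish long-range order at any fixed $d$, and they do not determine the overlap of the whole torus. Theorem \ref{equiv} propagates the Parisi structure over $o(1/\epsilon_D)$ steps, and the proof gives no explicit rate for $\epsilon_D$. The results thus do not exclude the droplet picture \cite{FH} or the scenarios of \cite{NS} at much larger scales. They show that a crossover to a trivial overlap, if there is one, must take place at a distance that diverges with the dimension. The Gaussian law of the couplings is used essentially, through the log-concavity of (\ref{planted}).

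\end{document}
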